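\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\setlist[enumerate]{label=(\roman*),parsep=0pt}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Nn}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gr}{\operatorname{graph}}

\begin{document}
\title{An $h$-Principle for the Frobenius Theorem below the Osgood Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\omega$ be any modulus of continuity that fails the Osgood condition, for example $t\log^{1+\eps}(1/t)$. We prove that every smooth tangent subbundle of a closed manifold is a limit in $C^{0,\beta}$, for all $\beta<\frac12$, of $C^\omega$-subbundles that are involutive in the sense of distributions and tangent to a topological foliation near every point. This holds in every rank, and in particular for contact structures. The condition on $\omega$ is necessary, and the statement is false for $\beta>\frac12$. We also prove a parametric version for continuous subbundles, and show that the exponential weight in the integrability criterion of Luzzatto, T\"ureli and War is optimal.
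\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed smooth manifold of dimension $n=r+q$, where $r,q\ge1$, and subbundles of $TM$ are continuous and have rank $r$. In suitable local coordinates $(x,y)\in\R^r\times\R^q$ a subbundle is spanned by vector fields $X_j=\partial_{x^j}+b_j\cdot\partial_y$, $1\le j\le r$. Their brackets are $[X_i,X_j]=F_{ij}(b)\cdot\partial_y$, where
\begin{equation}\label{F}
F_{ij}(b)=\partial_{x^i}b_j-\partial_{x^j}b_i+(\partial_yb_j)b_i-(\partial_yb_i)b_j .
\end{equation}

\begin{prop}[Frobenius \cite{Fro}]
A smooth subbundle is tangent to a foliation if and only if $F(b)=0$ in all such coordinates.
\end{prop}

Yao \cite{Yao} observed that $F(b)$ is a well-defined distribution when $b\in C^{0,\alpha}$ with $\alpha>\frac12$, and extended the theorem to log-Lipschitz subbundles. In that class the equation $F=0$ is rigid: its solutions cannot converge uniformly to a contact structure. We show that slightly below that class the equation is completely flexible, and so is the local existence of foliations.

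\subsection{The main result}

A \textbf{modulus} is a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ such that $\omega(0^+)=0$ and $\omega(t)/t$ is nonincreasing. It is \textbf{Osgood} if $\int_0^1dt/\omega(t)=\infty$. Thus $t\log\frac1t$ is Osgood, while $t^\alpha$ and $t\log^{1+\eps}\frac1t$ are not (for $\alpha<1$, $\eps>0$; only small $t$ matters). We write $C^\omega$ for the functions with modulus of continuity $O(\omega)$. To take norms of subbundles, we identify them with orthogonal projections for a fixed Riemannian metric.

\begin{defn}\label{def}
Let $\W\le TM$ be a subbundle.
\begin{enumerate}
\item $\W$ is \textbf{involutive} if it is $C^{0,\alpha}$ for some $\alpha>\frac12$ and \eqref{F} vanishes in the sense of distributions.
\item $\W$ is \textbf{locally foliated} if every point has a neighborhood parameterized by a homeomorphism $\Psi(u,v)$, defined on an open subset of $\R^r\times\R^q$, such that $\frac{\partial\Psi}{\partial u^1},\dots,\frac{\partial\Psi}{\partial u^r}$ exist, are continuous, and form a basis of $\W_{\Psi(u,v)}$.
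\item $\W$ is \textbf{foliated} if $M$ is covered by such parameterizations whose transition maps locally send plaques $\{v=\mathrm{const}\}$ into plaques.
\end{enumerate}
\end{defn}

Condition (i) is the distributional involutivity of \cite[Lemma 4.1 and Section 5.2]{Yao}. Condition (ii) is the conclusion of the Frobenius theorem in the form used there, without the H\"older estimates on $\Psi$.

\begin{thm}\label{main}
Let $\omega$ be a non-Osgood modulus and let $\V\le TM$ be any smooth subbundle. Then for all small $h>0$ there is a subbundle $\W_h\in C^\omega\cap C^{0,3/4}$ that is involutive and locally foliated, and satisfies
\[
\|\W_h-\V\|_{C^0}\le Ch,\qquad \|\W_h-\V\|_{C^{0,1/2}}\le C,
\]
with $C$ independent of $h$. In particular $\W_h\to\V$ in $C^{0,\beta}$ for every $\beta<\frac12$.
\end{thm}

There is no hypothesis on the brackets of $\V$, on its rank, or on the topology of $TM/\V$. For continuous subbundles we obtain a parametric, $C^0$-dense $h$-principle.

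\begin{thm}\label{param}
Let $(\V_t)_{t\in[0,1]^l}$ be a continuous family of subbundles, and let $\eps>0$. There is a homotopy $(\V_{t,s})_{0\le s\le1}$ with $\V_{t,0}=\V_t$ and $\|\V_{t,s}-\V_t\|_{C^0}<\eps$, such that $\V_{t,s}$ is locally foliated whenever $s=1$ or $\V_t$ is locally foliated.

Hence, in the $C^0$ topology, the inclusion of the locally foliated subbundles into all subbundles is a weak homotopy equivalence with dense image.
\end{thm}

The next statement shows that both thresholds in Theorem \ref{main} are sharp.

\begin{prop}\label{rigid}
Let $\V$ be a smooth subbundle that is not involutive.
\begin{enumerate}
\item For $\beta>\frac12$, $\V$ is not a limit in $C^{0,\beta}$ of involutive subbundles.
\item $\V$ is not a limit in $C^0$ of foliated subbundles.
\item Let $\omega$ be Osgood. Then locally foliated $C^\omega$-subbundles are foliated. If moreover $\omega(t)=O(t^\alpha)$ for some $\alpha>\frac12$, then involutive $C^\omega$-subbundles are foliated. By (ii), neither kind can converge uniformly to $\V$.
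\end{enumerate}
\end{prop}

Parts (i) and (ii) are routine. Part (iii) covers the moduli in \cite[Problem 6.5]{Yao} that are H\"older above $\frac12$; we include its short proof as the converse to Theorem \ref{main}.

By (ii), if $\V$ is not involutive then $\W_h$ is not foliated for small $h$. So being tangent to a foliation is not a local property in any non-Osgood class. For example, the standard contact structure on $S^3$ is a limit of involutive plane fields of class $C^{0,1^-}$ that are transverse to the Hopf fibers and are tangent to a foliation near each point.

Theorem \ref{main} also has a consequence for smooth vector fields. Luzzatto, T\"ureli and War \cite[Theorem 4]{LTW} proved that a continuous subbundle has integral manifolds if it is \emph{strongly asymptotically involutive}. In terms of vector fields \cite[Definition 1.13]{Yao}, a sufficient condition for this is \eqref{weight} below with $G(s)=t_0s$ for some $t_0>0$. With any smaller weight the condition holds for every subbundle.

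\begin{cor}\label{ltw}
Let $G:[0,\infty)\to[0,\infty)$ be nondecreasing with $G(s)/s\to0$ as $s\to\infty$. Let $X_j=\partial_{x^j}+b_j\cdot\partial_y$, $1\le j\le r$, be arbitrary continuous vector fields on a closed ball. Then there are smooth vector fields $X_j^\nu\to X_j$, converging uniformly, such that
\begin{equation}\label{weight}
\lim_{\nu\to\infty}\ \max_{i,j}\big\|[X_i^\nu,X_j^\nu]\big\|_{C^0}\cdot\exp G\big(\max_j\|\nabla X_j^\nu\|_{C^0}\big)=0 .
\end{equation}
\end{cor}

\subsection{Historical remarks on rigidity and flexibility}

The Frobenius theorem was extended to Lipschitz subbundles by Simi\'c \cite{Sim} and Rampazzo \cite{Ram}, and to log-Lipschitz subbundles by Yao \cite{Yao}. Criteria for continuous subbundles are given in \cite{LTW}, and for Pfaffian systems with H\"older data in \cite{ST}. For Sobolev vector fields, Colombo and Tione \cite{CT} studied when a vanishing bracket forces the flows to commute, and Bianchini and Talamini \cite{BT} found a pair for which it does not. Alberti, Massaccesi and Merlo \cite{AMM} found thresholds for the tangency of rough surfaces to a fixed non-involutive subbundle. In our result it is the subbundle that varies.

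The global existence theorems of Thurston \cite{Th2,Th3}, and Tsuboi's theorem on $C^1$-foliations \cite{Tsu}, produce foliations in a given homotopy class of plane fields. By Proposition \ref{rigid} (ii) these cannot in general be close to the given plane field. Theorem \ref{main} is closer in form to the Nash--Kuiper theorem \cite{Nash,Kui} and its H\"older versions \cite{CDS}. One difference is that our approximants are almost Lipschitz, although they converge only below the exponent $\frac12$.

The closest earlier construction is due to Bonatti and Franks \cite{BF}, who found a H\"older vector field in the plane tangent to a continuum of distinct foliations. We need this phenomenon in every rank and codimension, for every non-Osgood modulus, and in a form that can be inserted into a given subbundle. Two ideas come from the study of classifying spaces of foliations. One is Thurston's fragmentation of foliated products \cite{Th1}; see \cite{Nar} for an account. The other is the shrinking of supports, as in Mather's theorem \cite{Mat} and in \cite{Tsu}. Non-uniqueness for arbitrary non-Osgood moduli in the theory of the continuity equation is treated in \cite{CK}.

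\subsection{Overview of the proof}

We modify a subbundle only by pulling it back under maps close to the identity. This preserves involutivity wherever it already holds, so we can work one ball at a time. On a ball we construct a continuous map $\Theta$ with the following property (Theorem \ref{flat}): on a smaller ball, \emph{all} nearly horizontal subbundles have the same pullback under $\Theta$. That pullback is then also the pullback of the horizontal foliation, so it is involutive and locally foliated.

The map $\Theta$ is built from two operations.
\begin{itemize}
\item \emph{Fragmentation} moves points horizontally. It makes the pullback of any subbundle exactly horizontal outside a set that meets each vertical fiber in a sparse family of balls.
\item \emph{Compression} shrinks these balls by an arbitrarily large factor. Because $\omega$ is not Osgood, this has bounded cost in $C^\omega$.
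\end{itemize}
Infinite compression would merge leaves. Instead we stop at a large finite factor and repeat both operations inside the compressed region.

The exponent $\frac12$ comes from scaling. On a box of width $h$ along $\V$ and height $\Lambda h^2$ across it, $\V$ is nearly horizontal once $\Lambda$ is large. The modification then has size $h$ and oscillates at scale $h^2$.

\section{Connections, Pullbacks and Mollification}

\subsection{Preliminary tools}

We write $z=(x,y)$, use operator norms for matrices, and set
\[
\|f\|_\omega=\|f\|_\infty+\sup_{0<|z-z'|\le1}\frac{|f(z)-f(z')|}{\omega(|z-z'|)} .
\]
Every modulus satisfies $\omega(at)\le a\,\omega(t)$ for $a\ge1$. So $C^\omega$ is an algebra that contains the bounded Lipschitz functions and is preserved by composition with Lipschitz maps. For moduli $\omega',\omega$ and $0<t_0\le1$ we have
\begin{equation}\label{interp}
\|f\|_\omega\le\|f\|_{\omega'}\sup_{t\le t_0}\frac{\omega'(t)}{\omega(t)}+\Big(1+\frac2{\omega(t_0)}\Big)\|f\|_\infty .
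\end{equation}

\begin{lem}\label{smaller}
If $\omega$ is not Osgood, there is a non-Osgood modulus $\omega'$ with $\omega'(t)=o(\omega(t))$ as $t\to0$.
\end{lem}
\begin{proof}
By dominated convergence, choose $\Lambda_k\ge2^k$ with $\int_0^1dt/\max(\omega(t),\Lambda_kt)\le2^{-k}$. Put
$1/\omega'(t)=\sum_{k\ge1}1/\max(\omega(t),\Lambda_kt)$.
This is a non-Osgood modulus. The ratio $\omega(t)/\omega'(t)$ is at least the number of $k$ with $\Lambda_k\le\omega(t)/t$. That number tends to infinity, because $\omega(t)/t$ is unbounded.
\end{proof}

A \textbf{connection} is a bounded continuous map $b:\R^n\to\R^{q\times r}$, identified with the subbundle $\{dy=b\,dx\}$. A \textbf{solution} of $b$ is a $C^1$ map $\gamma$, from an open subset of $\R^r$ to $\R^q$, with $d\gamma=b(x,\gamma)$. A \textbf{first integral} is a continuous map $v$, from an open subset of $\R^n$ to $\R^q$, each of whose nonempty level sets is the graph of a solution.

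\begin{lem}\label{integral}
A connection is locally foliated near a point if and only if it has a first integral near that point. In that case the parameterization can be taken of the form $\Psi(x,c)=(x,\gamma_c(x))$ on a product of two balls.
\end{lem}
\begin{proof}
If $v$ is a first integral, then $(x,v)$ is continuous and injective, hence a homeomorphism onto an open set by invariance of domain. Its inverse has the stated form, and $\partial_x\Psi=(I,b\circ\Psi)$.

Conversely, let $\Psi$ be as in Definition \ref{def}. The $u$-derivative of its $x$-component is continuous and invertible. On a small product of balls, that component is therefore a $C^1$-diffeomorphism in $u$ for each $v$. Then $v\circ\Psi^{-1}$ is a first integral.
\end{proof}

For a smooth map $\Theta:\R^n\to\R^n$ write $\Theta^*(dy-b\,dx)=A\,dy-B\,dx$. If $A$ is everywhere invertible, we put $\Theta^*b=A^{-1}B$. This operation is compatible with composition. By the implicit function theorem, the preimage under $\Theta$ of the graph of a solution of $b$ is locally the graph of a solution of $\Theta^*b$.

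We use two kinds of smooth maps, both equal to the identity outside a compact set. A \textbf{horizontal map} has the form $\Phi(x,y)=(\phi(x,y),y)$ and need not be injective. If $\|b\|_\infty\|\partial_y\phi\|_\infty\le\frac12$, then
\begin{equation}\label{hor}
\Phi^*b=\big(I-(b\circ\Phi)\,\partial_y\phi\big)^{-1}(b\circ\Phi)\,\partial_x\phi,\qquad
\|\Phi^*b\|_\infty\le2\|\partial_x\phi\|_\infty\|b\|_\infty .
\end{equation}
A \textbf{vertical map} is a diffeomorphism $P(x,y)=(x,\pi(x,y))$. Its pushforward $P_*=(P^{-1})^*$ is affine:
\begin{equation}\label{ver}
P_*b=P_*0+P_\#b,\qquad P_*0=(\partial_x\pi)\circ P^{-1},\qquad P_\#b=(\partial_y\pi\cdot b)\circ P^{-1}.
\end{equation}

\subsection{The Frobenius tensor of a mollified connection}

For $\beta>\frac12$, the product $(f,g)\mapsto f\,\partial g$ is a local operation and is continuous from $C^{0,\beta}\times C^{0,\beta}$ to distributions \cite[Proposition 2.4 and Lemma 2.5]{Yao}. Hence \emph{a $C^{0,\beta}$-limit of involutive connections is involutive}.

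Let $f^\eps$ denote mollification at scale $\eps\le1$ by a fixed smooth kernel supported in the unit ball, and put $L(t)=\omega(t)/t$. For $f\in C^\omega$ we have $|\nabla f^\eps|+|\partial_\eps f^\eps|\le CL(\eps)$. The next lemma is a version of \cite[Theorem 1.15]{Yao} and of the commutator estimate in \cite{CET}.

\begin{lem}\label{comm}
Let $\omega(t)=O(t^\alpha)$ with $\alpha>\frac12$. If $b\in C^\omega$ is involutive near $\overline B(z,\eps)$, then
\[
|F(b^\eps)(z)|\le C\|b\|_\omega^2\int_0^\eps L(t)^2\,dt .
\]
\end{lem}
\begin{proof}
Since $F(b)^\eps(z)=0$, it suffices to estimate $f^\eps\partial g^\eps-(f\partial g)^\eps$ at $z$ when $\|f\|_\omega,\|g\|_\omega\le1$. Subtracting a constant from $f$ does not change this expression, so let $f(z)=0$. Then $|f^t|\le C\omega(\eps)$ on $B(z,\eps)$ for $t\le\eps$. Thus $f^\eps\partial g^\eps$ and its mollification are both $O(\eps L(\eps)^2)$ at $z$, which is acceptable because $L$ is nonincreasing. With dots for $t$-derivatives, we have in the sense of distributions
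\[
f^\eps\partial g^\eps-f\partial g=\int_0^\eps\Big(\dot f^t\,\partial g^t-\partial f^t\,\dot g^t+\partial(f^t\dot g^t)\Big)dt .
\]
Mollify at scale $\eps$ and move the last derivative onto the kernel. At $z$, the integrand is then at most $CL(t)^2+CL(\eps)L(t)\le CL(t)^2$.
\end{proof}

\begin{lem}\label{pull}
Let $b\in C^{0,\alpha}$, $\alpha>\frac12$, be involutive on an open set $U$. If $\Theta$ is smooth and $\Theta^*b$ is defined, then $\Theta^*b$ is involutive on $\Theta^{-1}(U)$.
\end{lem}
\begin{proof}
For a smooth connection, $-F$ is the restriction of $d(dy-b\,dx)$ to the subbundle. Hence $F(\Theta^*b^\eps)$ is $A^{-1}$ times the pullback of $F(b^\eps)$. By Lemma \ref{comm} it tends to zero locally uniformly on $\Theta^{-1}(U)$. Also $\Theta^*b^\eps\to\Theta^*b$ locally in $C^{0,\beta}$ for $\frac12<\beta<\alpha$.
\end{proof}

\section{Flattening a Connection on a Ball}

In this section we prove the local statement behind Theorems \ref{main} and \ref{param}. Fix a non-Osgood modulus $\omega'$, and a modulus $\omega$ with $\omega'=o(\omega)$ and $\omega(t)=O(t^{3/4})$.

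\begin{thm}[Flattening]\label{flat}
There is $C_0=C_0(n,\omega')\ge1$ with the following property. For $\delta>0$ and $0<\eta<1$ there are operators $T_s$, $0\le s\le1$, defined on all connections with $\|b\|_\infty\le\delta$, such that $T_0b=b$ and:
\begin{enumerate}
\item $(s,b)\mapsto T_sb$ is continuous in the uniform norm, $\|T_sb\|_\infty\le C_0\delta$, and $T_sb=b$ outside $B(0,3)$.
\item $T_1b=T_10$ on $B(0,2-\eta)$.
\item If $b$ is locally foliated near $\overline B(z,\eta)$, then $T_sb$ is locally foliated near $z$.
\item If $b\in C^{\omega'}$, then $\|T_1b\|_\omega\le C(1+\|b\|_{\omega'})$ with $C$ independent of $b$. If in addition $b$ is involutive near $\overline B(z,\eta)$, then $T_1b$ is involutive near $z$.
\end{enumerate}
In particular $T_1b$ is involutive and locally foliated on $B(0,2-\eta)$, whatever $b$ is.
\end{thm}

\subsection{Compression at bounded cost}

The failure of the Osgood condition enters through the following lemma.

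\begin{lem}\label{field}
For $k\ge1$ there is a smooth time-dependent vector field $Z^k(t,y)$ on $\R^q$, compactly supported in $(0,1)\times B(0,2)$, whose flow from time $0$ satisfies
\[
\pi_t^k(y)=\mu^k(t)\,y\quad\text{for }|y|\le1,\qquad 0<\mu^k\le1,\qquad \mu^k(1)=2^{-k}.
\]
The norms $\|Z^k\|_{\omega'}$, taken in $(t,y)$, and $\|\dot\mu^k\|_\infty$ are bounded independently of $k$.
\end{lem}
\begin{proof}
Put $L_j=2^j\omega'(2^{-j})$ for $j\ge0$. Then $\sum_j1/L_j\le2\int_0^1dt/\omega'(t)<\infty$. Divide $[0,1)$ into consecutive intervals $I_j$ with lengths proportional to $1/L_j$. Choose smooth $\sigma_j\ge0$, supported in the interior of $I_j$, with $\int\sigma_j=\log2$, $\sigma_j\le CL_j$ and $|\dot\sigma_j|\le CL_j^2$. Let $\zeta\in C_c^\infty(B(0,2))$ equal $1$ on $\overline B(0,1)$, and set
\[
Z^k(t,y)=-\sum_{j<k}\sigma_j(t)\,\zeta(2^jy)\,y .
\]
The $j$-th term is bounded by $C\omega'(2^{-j})$ and has Lipschitz constant at most $C(L_j+2^{-j}L_j^2)\le CL_j$. Its oscillation over a distance $d$ is thus at most $C\min(\omega'(2^{-j}),L_jd)\le C\omega'(d)$. The terms have disjoint supports, which gives the bound on $Z^k$.

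For $j<k$, during $I_j$ the flow shrinks $\overline B(0,2^{-j})$ homothetically by the factor $\frac12$. On that interval $|\dot\mu^k|\le CL_j2^{-j}\le C$.
\end{proof}

A \textbf{cell} is a set $Q\times2B$, where $Q\subset\R^r$ is an open cube, $B=B(w,\rho)\subset\R^q$, and $2B=B(w,2\rho)$. Its \textbf{core} is $Q\times B$. Given $\tau\in C_c^\infty(Q;[0,1])$, the \textbf{$k$-th compression} of the cell is the vertical map
\[
P(x,y)=\Big(x,\ w+\rho\,\pi^k_{\tau(x)}\big(\tfrac{y-w}\rho\big)\Big).
\]
It is compactly supported in the cell. On the core, its $y$-derivative is the scalar $\mu(x)=\mu^k(\tau(x))\le1$.

\begin{lem}\label{cell}
Let $P$ be as above.
\begin{enumerate}
\item $\|P_*0\|_\infty\le C(n,\omega')\,\rho\,\|d\tau\|_\infty$, and $\|P_*0\|_{\omega'}\le C$.
\item If $c$ vanishes on $Q\times(2B\setminus B)$, then $\|P_\#c\|_\infty\le\|c\|_\infty$ and $\|P_\#c\|_{\omega'}\le C\|c\|_{\omega'}$.
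\end{enumerate}
The constants do not depend on $k$ or $c$.
\end{lem}
\begin{proof}
Let $w=0$. Part (i) follows from $P_*0=\rho\,Z^k(\tau(x),y/\rho)\,d\tau(x)$.

For (ii), define $\tilde c$ on $\overline Q\times\R^q$ to equal $c$ for $y\in B$ and $0$ otherwise. It has the same modulus of continuity as $c$, since $c$ vanishes for $y\in\partial B$. Over $Q$ we have
\[
P_\#c=c-\tilde c+f,\qquad f(x,y)=\mu(x)\,\tilde c\big(x,y/\mu(x)\big),
\]
and $f=\tilde c$ where $\tau=0$. The uniform bound is clear, and it remains to estimate $f$. Normalize $\|c\|_{\omega'}=1$.

If $|y-y'|=d$, then $|f(x,y)-f(x,y')|\le C\mu\,\omega'(d/\mu)\le C\omega'(d)$. Now let $|x-x'|=d\le1$, with $\mu=\mu(x)\le\mu'=\mu(x')$, so that $\mu'-\mu\le Cd$. We may assume $|y|<\mu'\rho$, since otherwise both values of $f$ vanish. Then $|y/\mu-y/\mu'|\le Cd/\mu$, and
\[
|f(x,y)-f(x',y)|\le(\mu'-\mu)+C\mu\,\omega'(Cd/\mu)\le C\omega'(d).\qedhere
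\]
\end{proof}

\subsection{Fragmentation and one stage of the construction}

\begin{lem}\label{stage}
There is $C_1=C_1(n,\omega')\ge1$ with the following property. Let $K\subset\Omega\subset\R^n$ with $K$ compact and $\Omega$ open and bounded, and let $\delta,\eta>0$. Then there are a horizontal map $\Phi$, vertical maps $P^k$ $(k\ge1)$, compact sets $K'$ and $S\subset\Omega$, and an open set $\Omega'$ with $K'\subset\Omega'\subset\Omega$, such that:
\begin{enumerate}
\item $\Phi$ and $P^k$ are the identity outside $S$, and move points by less than $\min(\eta,\dist(S,\R^n\setminus\Omega))$. Also $\|\partial_x\phi\|_\infty\le C_1$ and $\|\partial_y\phi\|_\infty\le1/(2\delta)$.
\item $\partial_x\phi=0$ on $\Phi^{-1}(K)\setminus K'$.
\item If $\|b\|_\infty\le\delta$, then $\|P^k_*\Phi^*b\|_\infty\le2C_1\delta$ and $\|P^k_*\Phi^*b\|_{\omega'}\le C(1+\|b\|_{\omega'})$.
\item The $y$-derivative of $P^k$ has norm at most $2^{-k}$ on $\Omega'$. If $e$ vanishes outside $\Omega'$, then $\|P^k_\#e\|_{\omega'}\le C\|e\|_{\omega'}$.
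\item $(\Phi,P^k)$ is joined to $(\id,\id)$ by a $C^1$-continuous path of pairs of horizontal and vertical maps, along which (i) and the first bound in (iii) hold.
\end{enumerate}
Here $C$ is independent of $k$, $b$ and $e$.
\end{lem}

\begin{proof}
\emph{Step 1: a periodic fragmentation.} Let $N$ be a positive integer, to be fixed in Step 2, and let $J=N^q$. Choose $\nu\in C_c^\infty((-1,1)^q)$ with $\sum_{a\in\Z^q}\nu(y-a)=1$, and $\sigma\in C_c^\infty((0,1))$ with $\int\sigma=1$. Let $(a_j)_{j\in\Z}$ be a $J$-periodic sequence in $\Z^q$ that meets each class modulo $N\Z^q$ once per period. Put
\[
\nu_j(y)=\sum_{a\in a_j+N\Z^q}\nu(y-a),\qquad
\psi(t,y)=J\int_0^t\sum_{j\in\Z}\sigma(s-j)\,\nu_j(y)\,ds .
\]
Since $\sum_{j=1}^J\nu_j=1$, the function $\psi(t,y)-t$ is periodic in all variables. So it is bounded together with its derivatives. Define $\phi_0(x,y)=(\psi(x^1,y),\dots,\psi(x^r,y))$. The support $\Nn$ of $\partial_x\phi_0$ lies in the open set
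\[
\Nn^+=\bigcup_{i=1}^r\bigcup_{j\in\Z}\big\{(x,y):\ j<x^i<j+1,\ \ y\in a_j+N\Z^q+(-1,1)^q\big\}.
\]
For $m\in\Z^r$ let $Q_m=m+(-1,1)^r$, and let $E_m\subset\R^q$ be the projection of the part of $\Nn^+$ lying over $Q_m$. Modulo $N\Z^q$, the set $E_m$ is covered by $2r$ balls of radius $q$. These two numbers do not depend on $N$.

\medskip
\emph{Step 2: nested cells.} Number the classes of $\Z^r$ modulo $2\Z^r$ from $1$ to $2^r$. Cubes $Q_m$ of the same class are disjoint. By induction on the class, we choose for each $m$ an $N\Z^q$-periodic family $\mathcal B_m$ of open balls in $\R^q$ such that:
\begin{itemize}
\item the balls $2B$, $B\in\mathcal B_m$, are pairwise disjoint;
\item $\bigcup\mathcal B_m$ contains $E_m$, and contains $2B'$ whenever $B'\in\mathcal B_{m'}$, $m'$ is of an earlier class, and $Q_{m'}\cap Q_m\ne\varnothing$.
\end{itemize}
We work in the torus $\R^q/N\Z^q$. Put $n_0=0$ and $R_0=q$. Suppose each family of class less than $i$ has at most $n_{i-1}$ balls, of radius at most $R_{i-1}$. For $m$ of class $i$, the set to be covered lies in at most $n_i=2r+3^rn_{i-1}$ balls of radius $\rho=2R_{i-1}$. As long as two centers are at distance less than $4\rho$, delete one of them and replace $\rho$ by $5\rho$. The union of the balls only grows. The process ends with disjoint doubled balls and with $\rho\le R_i=2\cdot5^{n_i}R_{i-1}$.

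The numbers $R_i$ depend only on $r$ and $q$. We now fix $N\ge4R_{2^r}$, so that the doubled balls lift to disjoint balls in $\R^q$.

Consider the cells $Q_m\times2B$, $B\in\mathcal B_m$. Those of one class are disjoint. Let $Y_i$ be the union of $\Nn^+$ and all cells of class less than $i$. By construction,
\begin{equation}\label{nest}
\text{if $m$ is of class $i$, every point of $Y_i$ over $Q_m$ lies in a core $Q_m\times B$, $B\in\mathcal B_m$.}
\end{equation}
In particular $Y_i$ meets a cell of class $i$ only inside its core. To the cells over $Q_m$ we attach $\tau_m(x)=\tau(x-m)$, where $\tau\in C_c^\infty(Q_0;[0,1])$ equals $1$ on $[-\frac12,\frac12]^r$.

\medskip
\emph{Step 3: scaling and localization.} Choose $0<d<\eta$ with $7d<\dist(K,\R^n\setminus\Omega)$, and write $K(t)$ for the closed $t$-neighborhood of $K$. Let $S=K(5d)$, and let $\chi\in C_c^\infty(\R^n;[0,1])$ be supported in $S$ and equal to $1$ on $K(4d)$.

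Rescale all objects of Steps 1 and 2 by $(x,y)\mapsto(hx,\lambda y)$, keeping their names, where $\lambda=\Lambda\delta h$. Set
\[
\phi(x,y)=x+\chi(x,y)\big(\phi_0(x,y)-x\big).
\]
With $C$ depending only on $r$ and $q$, we have $|\phi-x|\le Ch$ and
\[
|\partial_x\phi|\le C+Ch\|\nabla\chi\|_\infty,\qquad|\partial_y\phi|\le C/(\Lambda\delta)+Ch\|\nabla\chi\|_\infty .
\]
Fix $\Lambda=4C$. Take $h$ so small that $|\phi-x|\le d$, that $|\partial_x\phi|\le2C$, that $|\partial_y\phi|\le1/(2\delta)$, and that all cells have diameter at most $2^{-r}d$.

Retain only the finitely many cells that meet $K(3d)$. They lie in the interior of $K(4d)$. Let $P_{(i)}$ be the composition of the $k$-th compressions of the retained cells of class $i$, and put
\[
P^k=P_{(2^r)}\circ\dots\circ P_{(1)},\qquad K'=\Nn\cap K(d),\qquad\Omega'=\Nn^+\cap\{z:\dist(z,K)<2d\}.
\]
The map $P^k$ moves points by at most $d$, so (i) holds. Part (ii) holds because $\Phi^{-1}(K)\subset K(d)$, and $\phi=\phi_0$ near this set.

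\medskip
\emph{Step 4: estimates.} Let $c$ be either $\Phi^*b$ or the connection $e$ in (iv). In both cases $c$ vanishes at the points of retained cells that are outside $\Nn^+$; for $\Phi^*b$ this follows from \eqref{hor}. Apply $P_{(1)},\dots,P_{(i-1)}$ to $c$, using either $*$ or $\#$. This changes $c$ only inside cells of class less than $i$. By \eqref{nest}, the result satisfies the hypothesis of Lemma \ref{cell} (ii) for each retained cell of class $i$.

Applying that lemma cell by cell gives the $C^{\omega'}$ bounds in (iii) and (iv). Each class increases the uniform norm by at most $C(n,\omega')R_{2^r}\lambda/h$, which is a constant multiple of $\delta$. With \eqref{hor}, this gives the first bound in (iii) for a suitable $C_1$.

Next let $z=(x,y)\in\Omega'$, and let $z_i$ be its image under $P_{(i-1)}\circ\dots\circ P_{(1)}$. Then $z_i\in Y_i\cap K(3d)$. By \eqref{nest}, the $y$-derivative of $P_{(i)}$ at $z_i$ is a scalar in $(0,1]$. Choose $m$ with $\tau_m(x)=1$, and let $i$ be its class. By \eqref{nest} again, $z_i$ lies in the core of a cell over $Q_m$, and this cell is retained. For this $i$ the scalar is $2^{-k}$, which proves (iv).

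For (v), first deform $\id$ to $\Phi$ by replacing $\chi$ with $s\chi$. Then deform $\id$ to $P^k$ by replacing each $\tau_m$ with $s\tau_m$. The same uniform estimates apply.
\end{proof}

\subsection{The iteration: Proof of Theorem \ref{flat}}

\emph{Step 1: the maps.} Put $K_0=\overline B(0,2)$, $\Omega_0=B(0,3)$ and $\delta_j=(2C_1)^j\delta$. For $j\ge1$, apply Lemma \ref{stage} to $(K_{j-1},\Omega_{j-1},\delta_{j-1},\eta_j)$, and call the results $\Phi_j$, $P_j^k$, $K_j$ and $\Omega_j$. Write $\Phi^{(j)}=\Phi_1\circ\dots\circ\Phi_j$. The numbers $\eta_j>0$ are chosen successively so that
\begin{equation}\label{eta}
\eta_j\le2^{-j-1}\eta,\qquad\operatorname{Lip}(\Phi^{(j-1)})\,\eta_j\le2^{-j},\qquad\delta_j\eta_j\le2^{-j}.
\end{equation}
Then $\Phi^{(j)}$ converges uniformly to a continuous map $\Phi^\infty$.

The compression exponents $k_j$ will be chosen in Step 2. Put $P_j=P_j^{k_j}$ and $P^{(j)}=P_1\circ\dots\circ P_j$. Since $P_j$ maps $\Omega_j$ into $\Omega_{j-1}$, Lemma \ref{stage} (iv) and the chain rule give
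\begin{equation}\label{contr}
|\partial_yP^{(j)}|\le2^{-k_j}\quad\text{on }\Omega_j .
\end{equation}
If $P_{j+1}(z)\neq z$, the vertical segment joining these two points lies in $\Omega_j$. Hence $|P^{(j+1)}-P^{(j)}|\le\eta_{j+1}$, and $P^{(j)}$ converges uniformly to a map $P^\infty$.

We claim that $P^\infty$ is a homeomorphism. For given $z$ and $j$, let $z_j$ be a limit point of $P_{j+1}\circ\dots\circ P_i(z)$ as $i\to\infty$. Then $P^\infty(z)=P^{(j)}(z_j)$ and $|z_j-z|\le\sum_{i>j}\eta_i$. If $P^\infty(z)=P^\infty(z')$, it follows that $z_j=z_j'$ for all $j$, so $z=z'$. All our maps are the identity outside $B(0,3)$. By compactness, $P^\infty$ is onto and $(P^{(j)})^{-1}\to(P^\infty)^{-1}$ uniformly. Thus
\[
\Theta_j:=\Phi^{(j)}\circ(P^{(j)})^{-1}\ \longrightarrow\ \Theta:=\Phi^\infty\circ(P^\infty)^{-1}\quad\text{uniformly},
\]
and these maps move points by at most $\eta$.

\medskip
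\emph{Step 2: convergence of the pullbacks.} Let $\|b\|_\infty\le\delta$. Put $b_0=b$ and $b_j=\Phi_j^*b_{j-1}$, so that $\|b_j\|_\infty\le\delta_j$ by \eqref{hor}. Then $\Theta_j^*b=P^{(j)}_*b_j$. By \eqref{ver}, for $j\ge1$,
\[
\Theta_{j+1}^*b-\Theta_j^*b=P^{(j)}_\#e_j,\qquad e_j=(P_{j+1})_*\Phi_{j+1}^*b_j-b_j .
\]
The connection $e_j$ vanishes outside $\Omega_j$, and $\|e_j\|_\infty\le2\delta_{j+1}$. By Lemma \ref{stage} (iii) and (iv),
\[
\|(P_j)_\#e_j\|_\infty\le2^{1-k_j}\delta_{j+1},\qquad\|(P_j)_\#e_j\|_{\omega'}\le A_j(1+\|b\|_{\omega'}),
\]
where $A_j$ \emph{does not depend on any of the exponents $k_i$}.

Suppose $k_1,\dots,k_{j-1}$ have been chosen. Then $P^{(j-1)}_\#$ is a fixed bounded operator on $C^\omega$. By \eqref{interp} and $\omega'=o(\omega)$, we can take $k_j$ so large that, for all $b$,
\begin{equation}\label{kj}
2^{1-k_j}\delta_{j+1}\le2^{-j}\delta,\qquad\|\Theta_{j+1}^*b-\Theta_j^*b\|_\omega\le2^{-j}(1+\|b\|_{\omega'}).
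\end{equation}
By \eqref{contr}, $\|\Theta_{j+1}^*b-\Theta_j^*b\|_\infty\le2^{-j}\delta$. We define $T_1b=\lim_j\Theta_j^*b$. If $b\in C^{\omega'}$, the limit exists in $C^\omega\subset C^{0,3/4}$. Part (iv) follows from \eqref{kj} and Lemma \ref{pull}.

For $1-2^{-j}\le s\le1-2^{-j-1}$, $j\ge0$, let $T_s$ be the pullback by
\[
\Phi^{(j)}\circ\tilde\Phi\circ\tilde P^{-1}\circ(P^{(j)})^{-1},
\]
where $(\tilde\Phi,\tilde P)$ runs through the path of Lemma \ref{stage} (v) from $(\id,\id)$ to $(\Phi_{j+1},P_{j+1})$. For $j\ge1$, the argument above gives $\|T_sb-\Theta_j^*b\|_\infty\le2^{-j}\delta$. This proves (i), with $C_0=2C_1+1$.

\medskip
\emph{Step 3: proof of (ii).} We claim that if $\Phi^{(j)}(z)\in K_0$, then $z\in K_j$ or $b_j(z)=0$. This is trivial for $j=0$. By induction, either $b_{j-1}(\Phi_j(z))=0$ or $\Phi_j(z)\in K_{j-1}$. In the first case $b_j(z)=0$ by \eqref{hor}. In the second case the claim follows from Lemma \ref{stage} (ii) and \eqref{hor}.

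Since $K_j\subset\Omega_j$, the claim and \eqref{contr} give
\[
|\Theta_j^*b-\Theta_j^*0|=|P^{(j)}_\#b_j|\le2^{-k_j}\delta_j\quad\text{on }\Theta_j^{-1}(K_0)\supset B(0,2-\eta).
\]
The right side tends to zero by \eqref{kj}.

\medskip
\emph{Step 4: preimages of graphs.} Let $\gamma=\gamma_0:\R^r\to\R^q$ be $\delta$-Lipschitz. Suppose $\gamma_{j-1}$ is $\delta_{j-1}$-Lipschitz. Then $y\mapsto\gamma_{j-1}(\phi_j(x,y))$ is a contraction with constant $\frac12$. Its fixed point $\gamma_j(x)$ is $\delta_j$-Lipschitz in $x$, and
\[
(\Phi^{(j)})^{-1}(\gr\gamma)=\gr\gamma_j,\qquad|\gamma_j-\gamma_{j-1}|\le\delta_{j-1}\eta_j\le2^{-j}.
\]
So $\gamma_j$ converges uniformly to some $\gamma_\infty$, and $\Phi^\infty$ maps $\gr\gamma_\infty$ into $\gr\gamma$.

Conversely, suppose $\Phi^\infty(x,y)\in\gr\gamma$. As in Step 1, $\Phi^\infty(x,y)=\Phi^{(j)}(x_j,y)$ for some $x_j$ with $|x_j-x|\le\sum_{i>j}\eta_i$. Then $y=\gamma_j(x_j)$, and \eqref{eta} gives $|y-\gamma_j(x)|\le2^{-j}$. Hence $y=\gamma_\infty(x)$.

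Applying $P^{(j)}$ and $P^\infty$, we conclude that
\begin{equation}\label{graphs}
\Theta_j^{-1}(\gr\gamma)=\gr\tilde\gamma_j,\qquad\Theta^{-1}(\gr\gamma)=\gr\tilde\gamma,
\end{equation}
for continuous maps $\tilde\gamma_j$ that converge uniformly to $\tilde\gamma$.

\medskip
\emph{Step 5: proof of (iii).} Suppose $b$ is locally foliated near $\Theta(z)$. By Lemma \ref{integral}, it has there a first integral $v$ whose level sets are graphs of solutions over one ball $B\subset\R^r$. Each such solution is $\delta$-Lipschitz. Extend it to a $\delta$-Lipschitz map $\gamma$ on $\R^r$, using the nearest point projection onto $\overline B$.

By \eqref{graphs}, the corresponding level set of $v\circ\Theta$ is the relatively open part of $\gr\tilde\gamma$ whose image under $\Theta$ lies over $B$. Near any point of this part, and for large $j$, the map $\Theta_j$ sends $\gr\tilde\gamma_j$ into the graph of $\gamma|_B$. So $\tilde\gamma_j$ is a solution of $\Theta_j^*b$ there. Passing to the uniform limit, $\tilde\gamma$ is a solution of $T_1b$. Thus $v\circ\Theta$ is a first integral of $T_1b$ near $z$, and Lemma \ref{integral} applies.

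For $s<1$ the same argument involves only finitely many maps and no limit. \qed

\section{Proofs of Main Results (Theorems \ref{main} and \ref{param})}

We first treat subbundles that are nearly constant at unit scale.

\begin{prop}\label{global}
Let $\omega$ be non-Osgood with $\omega(t)=O(t^{3/4})$. There are $\delta_*,C_*>0$, depending only on $n$ and $\omega$, with the following property. Let $g$ be a Riemannian metric on $M$ and let $\V$ be a smooth subbundle. Suppose that every $p\in M$ has a smooth chart $\kappa_p:B(0,20)\to M$, with $\kappa_p(0)=p$, in which
\begin{itemize}
\item $g$ is $\delta_*$-close in $C^1$ to the Euclidean metric;
\item $\V=\{dy=b\,dx\}$ with $\|b\|_{C^1}\le\delta_*$.
\end{itemize}
Then there is an involutive, locally foliated subbundle $\W$ that in every chart $\kappa_p$ is given by some $b$ with $\|b\|_{C^\omega(B(0,10))}\le C_*$.
\end{prop}

\begin{proof}
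For small $\delta_*$ the charts distort lengths by a factor at most $1.01$. The transition maps are isometries between metrics bounded in $C^1$. By the transformation law of the Christoffel symbols, their first two derivatives are bounded.

Call $|b|$ the \emph{slope} of a subbundle in a chart. Comparing with $\V$, we find $C_2=C_2(n)\ge1$ with the following property: if $\delta_*\le\eps\le1/C_2$, then slope at most $\eps$ at a point in one chart implies slope at most $C_2\eps$ at that point in every other chart. For such subbundles and any modulus, a bound for the norm on a small ball in one chart gives a bound in the others.

Choose a maximal $1$-separated set in $(M,g)$. By comparing volumes in a chart, it can be split into $m_0=m_0(n)$ \emph{colors} so that points of one color are more than $10$ apart. By Lemma \ref{smaller}, choose non-Osgood moduli $\omega_0,\dots,\omega_{m_0}=\omega$ with $\omega_{j-1}=o(\omega_j)$. Put
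\[
\eta=\frac1{10m_0},\qquad\eps_0=\delta_*,\qquad\eps_j=C_2\,C_0(n,\omega_{j-1})\,\eps_{j-1},
\]
and take $\delta_*$ so small that $\eps_{m_0}\le1/C_2$.

Let $\W_0=\V$. Suppose $\W_{j-1}$ has slope at most $\eps_{j-1}$ in all charts, and has $C^{\omega_{j-1}}$ norm on $B(0,10)$ bounded in terms of $n$ and $\omega$. For each $p$ of color $j$, write $\W_{j-1}$ in the chart $\kappa_p$. Multiply the coefficient matrix by a fixed cutoff that equals $1$ on $B(0,5)$ and is supported in $B(0,6)$, and call the result $b$. On $\kappa_p(B(0,4))$ replace $\W_{j-1}$ by $T_1b$, where $T_1$ is given by Theorem \ref{flat} for $(\omega_{j-1},\omega_j,\eps_{j-1},\eta)$. These sets are disjoint, and nothing changes outside the sets $\kappa_p(B(0,3))$. The resulting subbundle $\W_j$ satisfies the inductive hypotheses, by parts (i) and (iv) of that theorem.

Let $U_j$ be the largest open set on which $\W_j$ is involutive and locally foliated. Any $z\in M$ is within distance $1$ of a point of some color $j$. By Theorem \ref{flat}, $U_j$ contains the $g$-ball of radius $\frac12$ about $z$. By parts (iii) and (iv), each later step reduces this radius by at most $2\eta$. Hence $z\in U_{m_0}$, and we take $\W=\W_{m_0}$.
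\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replace $\omega$ by $\min(\omega(t),t^{3/4})$, which is still a non-Osgood modulus. Fix a metric $g$. For $\Lambda\ge1$ and small $h\le1/\Lambda$, define
\[
g_h=h^{-2}g|_{\V}\ \oplus\ (\Lambda h^2)^{-2}g|_{\V^\perp},
\]
where $\V^\perp$ is the $g$-orthogonal complement. For $p\in M$ let $\xi$ be normal coordinates at $p$ in which $\V_p=\R^r\times\{0\}$. Choose an orthonormal coframe $E(\xi)\,d\xi$ adapted to $\V\oplus\V^\perp$, with $E(0)=I$ and with $C^1$ bounds uniform in $p$.

Let $D=\operatorname{diag}(hI_r,\Lambda h^2I_q)$, and define $\kappa_p$ by $\xi=Dz$. In this chart
\[
g_h=|\tilde E(z)\,dz|^2,\qquad\tilde E(z)=D^{-1}E(Dz)D,
\]
and $\V$ is the kernel of the last $q$ rows of $\tilde E$. On $B(0,20)$ the matrix $E(Dz)-I$ is $O(h)$ in $C^1$. Conjugation by $D$ multiplies its entries by at most $1/(\Lambda h)$. Hence $\|\tilde E-I\|_{C^1}\le C/\Lambda$, with $C$ independent of $h$, $\Lambda$ and $p$.

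Fix $\Lambda$ so large that Proposition \ref{global} applies to $(g_h,\V)$, and let $\W_h$ be the subbundle it gives. In the coordinates $\xi$, it has coefficient matrix $a(\xi)=\Lambda h\,b(D^{-1}\xi)$ with $\|b\|_{C^\omega(B(0,10))}\le C_*$. Thus $|a(0)|\le Ch$, which gives $\|\W_h-\V\|_{C^0}\le Ch$. For $|\xi|\le\Lambda h^2$ we have
\[
|a(\xi)-a(0)|\le C\Lambda h\Big(\frac{|\xi|}{\Lambda h^2}\Big)^{1/2}\le C|\xi|^{1/2}.
\]
For points more than $\Lambda h^2$ apart, the $C^{0,1/2}$ estimate for $\W_h-\V$ follows from the $C^0$ estimate. Interpolation gives $\|\W_h-\V\|_{C^{0,\beta}}\le Ch^{1-2\beta}$ for $\beta<\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{param}]
Fix a metric $g$ and one pair $\omega',\omega$ for Theorem \ref{flat}. Let $\eps_0>0$ be small.

Cover $[0,1]^l$ by small open cubes $I_a$, split into $2^l$ classes of pairwise disjoint cubes. Choose continuous $\chi_a$, with values in $[0,1]$ and compact support in $I_a$, so that the sets $\{\chi_a=1\}$ cover. Pick $t_a\in I_a\cap[0,1]^l$. For $p\in M$, let $\kappa_{p,a}$ be the normal chart of $h^{-2}g$ at $p$ that sends $\R^r\times\{0\}$ to $(\V_{t_a})_p$. By uniform continuity, if the cubes and $h$ are small enough, then $h^{-2}g$ is nearly Euclidean in these charts. Moreover $\V_t$ has slope at most $\eps_0$ on $B(0,20)$ for all $t\in I_a\cap[0,1]^l$.

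Choose and color a maximal $1$-separated set for $h^{-2}g$, as in Proposition \ref{global}. Given $(t,s)$, we modify $\V_t$ in $2^lm_0$ steps. We run through the classes $i$, and for each class through the colors $j$. At step $(i,j)$, if $t$ lies in a cube $I_a$ of class $i$, we apply $T_{s\chi_a(t)}$ in the charts $\kappa_{p,a}$ with $p$ of color $j$. Otherwise we do nothing.

As before, the bound on the angle with $\V_t$ grows by a fixed factor at each step. For small $\eps_0$, all steps are therefore defined and the result $\V_{t,s}$ is $\eps$-close to $\V_t$. It is continuous in $(t,s)$ by Theorem \ref{flat} (i), and $\V_{t,0}=\V_t$.

By Theorem \ref{flat} (iii), every step preserves the property of being locally foliated on all of $M$. If $s=1$, choose $a$ with $\chi_a(t)=1$. The $m_0$ consecutive steps belonging to its class create this property, as in Proposition \ref{global}.

It follows that every map of pairs from $([0,1]^l,\partial[0,1]^l)$ to (all subbundles, locally foliated subbundles) deforms, through maps of pairs, into the locally foliated ones. This gives the weak homotopy equivalence.
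\end{proof}

\section{Sharpness of the Two Thresholds}

\begin{proof}[Proof of Proposition \ref{rigid}]
(i) This is the continuity of $F$ on $C^{0,\beta}$, noted before Lemma \ref{comm}.

\medskip
(ii) Suppose foliated subbundles $\W_k$ converge uniformly to $\V$. Around any point take a chart $B(0,2)$ in which $\W_k$ has slope at most $1$ for large $k$. The leaf of $\W_k$ through $0$ projects to $\R^r$ by a local diffeomorphism. The lift of a radial segment of length less than $1$ stays in a compact subset of the chart. That subset is covered by finitely many foliation charts, so the lift exists along the whole segment. Hence the leaf contains the graph of a $1$-Lipschitz solution over the unit ball.

By the Arzel\`a--Ascoli theorem, $\V$ has a solution through the given point. Equality of its mixed partial derivatives gives $F=0$ there. Thus $\V$ is involutive, a contradiction.

\medskip
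(iii) By Osgood's uniqueness theorem \cite{Osg}, a curve tangent to a locally foliated $C^\omega$-subbundle stays locally in a plaque of any parameterization. So the parameterizations are compatible, which proves the first assertion. For the second, it suffices to show that a connection $b\in C^\omega$ that is involutive near $0$ is locally foliated near $0$. We mollify at a scale that grows along the flow, in the spirit of the losing estimates of \cite{BC}.

We may assume $\frac12<\alpha<1$. Let $L(t)=\omega(t)/t$, and put
\[
\tilde L(\eps)=\Big(\frac1\eps\int_0^\eps L(t)^2dt\Big)^{1/2},\qquad\text{so that}\quad L(\eps)\le\tilde L(\eps)\le C\eps^{\alpha-1}\quad(\eps\le1).
\]
Splitting the integral at $\eps^N$, where $N=1/(2\alpha-1)$, gives $\tilde L(\eps)\le CL(\eps^N)$. The substitution $t=\eps^N$ and the Osgood condition then give $\int_0^1d\eps/(\eps\tilde L(\eps))=\infty$.

Fix $A$ such that $|\sum_ix^i\partial_yb_i^\eps|\le\frac12A\tilde L(\eps)$ whenever $|x|\le1$. Let $\eps(t)$, $0\le t\le1$, solve $\dot\eps=A\eps\tilde L(\eps)$. By the divergence of the last integral, $\eps(1)\to0$ as $\eps(0)\to0$. For $x$ and $c$ in small fixed balls about the origin, solve
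\[
\partial_tU=b^{\eps(t)}(tx,U)\,x,\qquad U(0,x)=c,
\]
and put $w_j=\partial_{x^j}U-t\,b_j^{\eps(t)}(tx,U)$. Then $w_j=0$ at $t=0$, and differentiation gives
\[
\partial_tw_j=\Big(\sum_ix^i\partial_yb_i^\eps\Big)w_j+t\sum_ix^iF_{ji}(b^\eps)-t\,\dot\eps\,\partial_\eps b_j^\eps .
\]
By Lemma \ref{comm}, $|F(b^\eps)|\le C\eps\tilde L(\eps)^2$. Therefore
\[
|\partial_tw_j|\le\frac{\dot\eps}{2\eps}|w_j|+C\dot\eps\,\eps^{\alpha-1}.
\]
Integrating with the factor $\eps^{-1/2}$ and using $\alpha>\frac12$, we get $|w_j(1,x)|\le C\eps(1)^\alpha$.

As $\eps(0)\to0$, a subsequence of the maps $U(1,\cdot)$ thus converges in $C^1$ to a solution $\gamma_c$ of $b$ with $\gamma_c(0)=c$. Osgood uniqueness along rays shows that $(x,c)\mapsto(x,\gamma_c(x))$ is continuous and injective. By invariance of domain, it is the required parameterization.
\end{proof}

\section{Further Remarks}

\subsection{The exponential weight in asymptotic involutivity}

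\begin{proof}[Proof of Corollary \ref{ltw}]
Since $G(s)=o(s)$, we can choose $0<\eps_k\le e^{-k}$ such that the numbers $\Lambda_k=2^k\log(1/\eps_k)$ satisfy $G(k\Lambda_k)\le\frac14\log(1/\eps_k)$. Define a modulus by
\[
\frac1{\omega(t)}=t^{-3/4}+\sum_{k\ge1}\frac1{\Lambda_k\max(t,\sqrt{\eps_kt})} .
\]
The $k$-th summand has integral at most $3\cdot2^{-k}$ over $(0,1)$, so $\omega$ is not Osgood. Also $\omega(t)\le t^{3/4}$ and $\omega(\eps_k)/\eps_k\le\Lambda_k$.

Extend $b$ to a continuous periodic connection, and approximate it by smooth periodic ones. Theorem \ref{main}, applied on a torus, gives involutive connections $\tilde b\in C^\omega$ arbitrarily close to $b$ in the uniform norm. Fix one of them. For large $k$ we have $\|\nabla\tilde b^{\eps_k}\|_\infty\le C\Lambda_k\le k\Lambda_k$. By Lemma \ref{comm}, $\|F(\tilde b^{\eps_k})\|_\infty\le C\eps_k^{1/2}$. For the connection $\tilde b^{\eps_k}$, the expression in \eqref{weight} is therefore at most $C\eps_k^{1/4}$. A diagonal sequence finishes the proof.
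\end{proof}

\subsection{Regularity of the local parameterizations}

In the log-Lipschitz theorem of \cite{Yao}, $\Psi$ and $\Psi^{-1}$ are H\"older with exponent close to $1$. No such estimate is possible in Theorem \ref{main}.

\begin{prop}\label{holder}
Let $0<\alpha,\theta<1$ with $\alpha+\theta>1$. If $b\in C^{0,\alpha}$ has a first integral $v\in C^{0,\theta}$, then $v$ is constant along every $C^1$ curve in its domain that is tangent to $b$.
\end{prop}
\begin{proof}
Let $(x(t),y(t))$ be such a curve, and let $\gr\gamma$ be the level set of $v$ through its point at time $t_0$. The function $f(t)=|y(t)-\gamma(x(t))|$ satisfies $f(t_0)=0$ and $|\dot f|\le Cf^\alpha$. Hence $f(t)\le C|t-t_0|^{1/(1-\alpha)}$. So $v$ changes along the curve by $O(|t-t_0|^{\theta/(1-\alpha)})$, and its derivative at $t_0$ is zero.
\end{proof}

Take $\omega(t)=t\log^2\frac1t$, so that $\W_h\in C^{0,\alpha}$ for every $\alpha<1$. If $\W_h$ had a H\"older first integral near every point, it would be foliated by Proposition \ref{holder}. So when $\V$ is not involutive and $h$ is small, there is a point near which no first integral of $\W_h$ is H\"older continuous of any exponent.

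\subsection{Problems at the borderline}

Theorem \ref{main} gives a bounded sequence in $C^{0,1/2}$, and Proposition \ref{rigid} excludes convergence in any higher H\"older class. We have not decided whether convergence is possible at the endpoint.

\begin{prob}
Which smooth subbundles are limits of involutive subbundles in the norm of $C^{0,1/2}$?
\end{prob}

Proposition \ref{holder} suggests a second threshold.

\begin{prob}
Let $\alpha,\theta>0$ with $\alpha+\theta<1$. Is every smooth subbundle a uniform limit of $C^{0,\alpha}$-subbundles that have $C^{0,\theta}$ first integrals near every point?
\end{prob}

\end{document}
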